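\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand\Def[1]{\textbf{#1}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\PP{\mathbb{P}}
\newcommand\cS{\mathcal{S}}
\newcommand\Sym{\mathrm{S}_2}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}{Question}

\title{Determinantal Powers in Four Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An \emph{exponent} of a hyperbolic form $h$ is a positive integer $r$ such
that $h^r$ is the determinant of a definite Hermitian pencil. In three
variables every positive integer is an exponent, by the theorem of Helton and
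Vinnikov. We show that in four variables the problem is universal. For every
finite system of polynomial equations in unitary matrices, there is an
irreducible hyperbolic form in four variables whose exponents are exactly the
sizes of the solutions. It follows that no algorithm decides whether some
power of a hyperbolic form has a definite determinantal representation. This
holds in four variables, in a fixed degree, and for irreducible forms with
spectrahedral cones. We also give a negative answer to a question of Sanyal
and Saunderson on pencils for spectral polyhedra.
\end{abstract}
\maketitle

\section{Introduction}

A real form $h$ of degree $d$ on $\R^n$, normalized by $h(e)=1$, is
\Def{hyperbolic} with respect to $e$ if $t\mapsto h(te-u)$ has only real roots
for every $u\in\R^n$. These roots are the \Def{eigenvalues} of $u$. The points
with positive eigenvalues form an open convex cone $C(h)$~\cite{Garding}. By a
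\Def{pencil} we mean a real-linear map $L$ into the Hermitian matrices of some
size, and we call $C(h)$ \Def{spectrahedral} if it equals $\{u:L(u)\succ0\}$
for some pencil. The subject of this paper is the set
\[
    \Exp(h) \ := \ \{ r\ge 1 : h^r=\det L \text{ for a pencil $L$ with }
    L(e)\succ 0\}
\]
of \Def{exponents} of $h$. After a congruence we may assume that $L(e)=I$.
Then $L(u)$ has the eigenvalues of $u$, each repeated $r$ times. A Hermitian
pencil for $h^r$ gives a real symmetric pencil for $h^{2r}$, so the existence
of an exponent does not depend on which kind is used.

Lax~\cite{Lax} conjectured that every hyperbolic form in three variables is
the determinant of a definite symmetric pencil. This follows from the work of
Helton and Vinnikov~\cite{HV}; see~\cite{LPR}. In more variables a dimension
count rules this out, and two weaker statements have been studied.

The first asks only that $C(h)$ be spectrahedral. It is true for strictly
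hyperbolic forms by a recent theorem of Kummer and Netzer~\cite{KN}, and false
in general~\cite{OAI1,OAI2}. The second asks for an exponent. Netzer and
Thom~\cite{NT12} proved that quadratic forms have one.
Br\"and\'en~\cite{Branden} found a form that has none, using a rank inequality
violated by the V\'amos matroid. Kummer~\cite{Kummer} studied a specialization
of it in four variables, which has a spectrahedral cone but no exponent.
Netzer, Plaumann, and Thom~\cite{NPT} gave a necessary condition in terms of
sums of squares. These results leave the problem of characterizing the forms
that have an exponent. We show that, from four variables on, no effective
characterization exists.

In Section~\ref{sec:roots}, we translate an arbitrary system of polynomial
equations in unitary matrices into the problem of extracting a linear square
root from a quadratic matrix polynomial. In Section~\ref{sec:forms}, we show
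that this is the same as finding a pencil for a power of an explicit
irreducible hyperbolic form in many variables.

Section~\ref{sec:four} can be read on its own. There we attach to every
hyperbolic form a hyperbolic form in four variables with the same exponents
(Theorem~\ref{thm:four}). The new surface contains many pairwise skew lines,
and they force a block structure on each of its pencils. A projective plane
has no skew lines, which is why the argument does not conflict with the
Helton--Vinnikov theorem.

Section~\ref{sec:undecidable} contains the main results. The set of sizes of
the solutions of any unitary system is the set of exponents of an irreducible
form in four variables (Theorem~\ref{thm:universal}). The existence of an
exponent is undecidable for such forms, even in a fixed degree
(Theorem~\ref{thm:undecidable}). Other problems about matrices of unbounded
size are known to be undecidable, notably operator solutions of binary linear
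systems (Slofstra~\cite{Slofstra}) and multilinear representations of matroids
(K\"uhne and Yashfe~\cite{KY}). The additional difficulty here is that $h$
prescribes the \emph{entire} spectrum of the pencil, so the spectrum must not
depend on the unknown solution.

This work started from a question of Sanyal and Saunderson~\cite{SS}. They
proved that spectral polyhedra are spectrahedra, using pencils whose
determinants have many extra factors, and asked whether there are pencils with
exactly the required eigenvalues. In Section~\ref{sec:spectral}, we show that
there are not. Section~\ref{sec:misc} collects further consequences and open
problems. In particular, our results do not settle whether spectrahedrality
itself is decidable.

\section{Square roots}\label{sec:roots}

A \Def{unitary system} $\cS$ is a finite list of equations $p=0$, where each
$p$ is a complex linear combination of words in unknowns $U_a$ and $U_a^*$.
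The empty word and zero coefficients are allowed. The \Def{shape} of $\cS$ is
the list of words in each equation, and $\cS$ is \Def{rational} if its
coefficients lie in $\Q(i)$. We write $\Dim(\cS)$ for the set of $r\ge1$ such
that $\cS$ has a solution in unitary $r\times r$ matrices.

In this section, a scalar matrix $M$ acts on matrices with $r\times r$ blocks
as $M\otimes I_r$, and we usually omit the second factor. All constructions
are effective and stay over $\Q(i)$ when $\cS$ is rational. The sizes of the
scalar matrices depend only on the shape of $\cS$.

The first step makes the equations linear. It uses the familiar fact that a
product of unitaries is detected by the unitarity of a block matrix.

\begin{lem}\label{lem:linear}
    There are positive integers $c_1<\dots<c_J$ and matrices
    $M_1,\dots,M_J\in\C^{2\times k}$ of rank two with the following
    properties for every $r\ge1$.
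    \begin{enumerate}
    \item[(i)] We have $r\in\Dim(\cS)$ if and only if there are
    $D_j\in\C^{2r\times2r}$ with $D_j^*D_j=c_jI$ and $\sum_jD_jM_j=0$.
    \item[(ii)] If $A_j\in\C^{2r\times 2r}$ and $\sum_jM_j^tA_jM_j=0$, then
    all $A_j$ vanish.
    \end{enumerate}
\end{lem}
\begin{proof}
    Introduce a new unknown for each adjoint and each subword. We may then
    assume that the unknowns are $U_0=I,U_1,\dots,U_q$ and that every equation
    has the form $U_aU_b=U_c$ or $\sum_a\gamma_aU_a=0$.

    We view a $2r\times2r$ matrix as a pair of block columns. A linear
    equation among the block columns of the $D_j$ is one column of a system
    $\sum_jD_jM_j=0$. If $\xi$ and $\eta$ are linear combinations of block
    columns, we can require that $(\xi,\eta)$ have Gram matrix $cI$. To do so,
    we add an unknown $D$ with $D^*D=cI$ and the equations $D=(\xi,\eta)$.

    Start with unitary unknowns $D_a=(\xi_a,\eta_a)$ for $0\le a\le q$, and
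    require that
    \begin{itemize}
    \item $(\xi_a,\eta_0)$ has Gram matrix $I$, for all $a$;
    \item $(\xi_a+\eta_a,\ \xi_0-\eta_0)$ has Gram matrix $2I$, for all $a$;
    \item $(\xi_0+\eta_a,\ \xi_b-\eta_c)$ has Gram matrix $2I$, for each
    equation $U_aU_b=U_c$;
    \item $\sum_a\gamma_a\xi_a=0$, for each equation $\sum_a\gamma_aU_a=0$.
    \end{itemize}
    These conditions are preserved when all unknowns are multiplied on the
    left by one unitary matrix, so we may assume that $D_0=I$. The first
    condition then says that $D_a$ is block diagonal, and the second that
    $D_a=U_a\oplus U_a$ for a unitary $U_a$. The third concerns
    $\left(\begin{smallmatrix}I&U_b\\U_a&-U_c\end{smallmatrix}\right)$ and
    holds exactly when $U_b=U_a^*U_c$. This gives (i), with all constants
    equal to $1$ or $2$.

    Next, for each unknown $D$, add two unknowns $D',D''$ with the same
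    constant, together with the equations $D=D'$, $D'=D''$, and $D''=D$. Each
    of these matrix equations occupies a pair of columns of the system. Every
    unknown $D_j$ now occurs, with coefficient $\pm I_2$, in two such
    equations that have no other unknown in common. Hence $M_j$ has rank two,
    and $\pm A_j$ is a block of $\sum_lM_l^tA_lM_l$. This gives (ii).

    Finally, number the unknowns $1,\dots,J$, and replace $D_j$ by $2^jD_j$
    and $M_j$ by $2^{-j}M_j$. The constants become strictly increasing.
\end{proof}

Let $\Gamma:=c_1I_4\oplus\dots\oplus c_JI_4$, and let $\Phi$ be the
$4J\times(k+2)$ matrix obtained by stacking the matrices $M_j\oplus I_2$. We
call a matrix $X$ of size $4Jr$ \Def{split} if it commutes with $\Gamma$, that
is, if $X=X_1\oplus\dots\oplus X_J$ with blocks of size $4r$. Since each
$M_j\oplus I_2$ has full row rank, a split matrix with $X\Phi=0$ is zero.

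\begin{lem}\label{lem:corner}
    We have $r\in\Dim(\cS)$ if and only if there is a split matrix $X$ with
    $X^*X=\Gamma$ and $\Phi^tX\Phi=0$.
\end{lem}
\begin{proof}
    If
    $X_j=\left(\begin{smallmatrix}A_j&B_j\\D_j&C_j\end{smallmatrix}\right)$,
    then
    \[
        \Phi^tX\Phi \ = \ \sum_j
        \begin{pmatrix}M_j^tA_jM_j&M_j^tB_j\\D_jM_j&C_j\end{pmatrix}.
    \]
    If this vanishes, then $\sum_jD_jM_j=0$, and $A_j=0$ by
    Lemma~\ref{lem:linear}(ii). So $X^*X=\Gamma$ yields $D_j^*D_j=c_jI$.
    Conversely, given $D_j$ as in Lemma~\ref{lem:linear}(i), take $A_j=C_j=0$
    and $B_j=D_j^t$.
\end{proof}

We now hide the condition $\Phi^tX\Phi=0$ in the requirement that a certain
rational matrix function be linear. We identify $\R^2$ with $\C$ and write
$\zeta$ for its points.

\begin{prop}\label{prop:root}
    There is a real-linear map $S:\R^2\to\R^{m\times m}$ such that
    $Q(\zeta):=S(\zeta)^tS(\zeta)$ has the following property. We have
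    $r\in\Dim(\cS)$ if and only if
    \[
        A(\zeta)^2 \ = \ Q(\zeta)\otimes I_r
    \]
    for some pencil $A$ on $\R^2$. If $\cS$ is rational, then $Q$ has rational
    coefficients.
\end{prop}
\begin{proof}
    Let $F$ be the orthogonal projection of $\C^{4J}\oplus\C^{k+2}$ onto the
    graph $\{(\Phi v,v)\}$, and let $E=I-F$. Call a matrix \emph{padded} if it
    has the form $X\oplus0$ with $X$ split. For $Y=X\oplus0$, the equation
    $F^tYF=0$ is equivalent to $\Phi^tX\Phi=0$. Moreover,
    \begin{equation}\label{eqn:inj}
        Y\mapsto GYG' \text{ is injective on padded matrices for }
        G\in\{E,E^t\},\ G'\in\{E,F\}.
    \end{equation}
    Indeed, the kernel of $G$ is the graph of $\Phi$ or of $\overline\Phi$, and
    meets $\C^{4J}\oplus0$ trivially. So $GYG'=0$ implies $YG'=0$. If $G'=F$,
    then $X\Phi=0$ and hence $Y=0$. If $G'=E$, then $EY^*=0$, and the first
    observation gives $Y^*=0$.

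    Put
    \[
        \widehat\Gamma:=\Gamma\oplus0,\qquad
        V(\zeta):=\zeta E+\bar\zeta F,\qquad
        R(\zeta):=V(\zeta)^*\,\widehat\Gamma\,V(\zeta).
    \]
    The matrix $V(\zeta)$ is unitary for $|\zeta|=1$. Let $S(\zeta)$ be the
    real matrix of the complex-linear map $\widehat\Gamma^{1/2}V(\zeta)$. Then
    $Q$ is the real matrix of $R$, so it is rational when $\cS$ is. A constant
    unitary change of basis turns $Q$ into $R\oplus\overline R$, and we work
    with the latter.

    Suppose that $X$ is as in Lemma~\ref{lem:corner}, and let $Y=X\oplus0$.
    Each $X_j$ is a multiple of a unitary matrix, so
    $Y^*Y=YY^*=\widehat\Gamma$. Since $F^tYF=0$, the function
    \[
        B(\zeta) \ := \ \zeta^{-1}\,V^tYV
        \ = \ \zeta\,E^tYE+\bar\zeta\,(E^tYF+F^tYE)
    \]
    is real-linear. It satisfies $B^*B=R$ and $BB^*=\overline R$. Hence
    $A=\left(\begin{smallmatrix}0&B^*\\B&0\end{smallmatrix}\right)$ is the
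    required square root.

    Conversely, let
    $A=\left(\begin{smallmatrix}T&B^*\\B&T'\end{smallmatrix}\right)$ be a
    pencil with $A^2=R\oplus\overline R$. Restrict to $|\zeta|=1$, where only
    the powers $\zeta^{\pm1}$ occur in $A$. The Hermitian matrix
    $(V\oplus\overline V)A(V\oplus\overline V)^*$ has square
    $\widehat\Gamma\oplus\widehat\Gamma$. It therefore commutes with
    $\widehat\Gamma\oplus\widehat\Gamma$ and vanishes on the kernel of this
    matrix. So its blocks
    \[
        \widetilde T:=VTV^* \qquad\text{and}\qquad
        \widetilde B:=\overline VBV^*
    \]
    are Laurent polynomials in $\zeta$ with padded coefficients. We have
    \[
        ETE=E\widetilde TE,\qquad ETF=\zeta^{-2}E\widetilde TF .
    \]
    By~\eqref{eqn:inj}, the first equation confines the powers of $\zeta$ in
    $\widetilde T$ to $\{-1,1\}$, and the second confines them to $\{1,3\}$.
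    As $\widetilde T$ is Hermitian on the circle, $\widetilde T=0$. Similarly,
    \[
        E^tBE=\zeta^2E^t\widetilde BE,\qquad
        E^tBF=E^t\widetilde BF,\qquad
        F^tBF=\zeta^{-2}F^t\widetilde BF .
    \]
    The first two equations confine the powers in $\widetilde B$ to
    $\{-3,-1\}\cap\{-1,1\}$. Thus $\widetilde B=\zeta^{-1}Y$ for a constant
    padded matrix $Y$. The third equation gives $F^tYF=0$, because
    $\zeta^{-3}$ does not occur in $B$. Finally,
    $Y^*Y=\widetilde T^2+\widetilde B^*\widetilde B=\widehat\Gamma$, and
    Lemma~\ref{lem:corner} applies.
\end{proof}

\section{Hyperbolic forms}\label{sec:forms}

Let $Q=S^tS$ be as in Proposition~\ref{prop:root}. For
$y=(y_0,\zeta)\in\R^3$, put $P(y):=y_0^2I_m+Q(\zeta)$. Write $\Sym\R^m$ for
the space of real symmetric $m\times m$ matrices. We consider the form
\begin{equation}\label{eqn:g}
    g(x,Z,y) \ := \ \det\bigl(xZ-P(y)\bigr)
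\end{equation}
of degree $2m$ on $\R\times\Sym\R^m\times\R^3$, and the point $e=(1,I,0)$.
Hyperbolic forms built as Schur complements from positive semidefinite
quadratic matrices also underlie the counterexample in~\cite{OAI1}.

\begin{lem}\label{lem:g}
    The form $g$ is hyperbolic with respect to $e$ and irreducible over $\C$,
    and $C(g)$ is spectrahedral.
\end{lem}
\begin{proof}
    The eigenvalues of $(x,Z,y)$ are those of the symmetric matrix
    $\left(\begin{smallmatrix}Z&P(y)^{1/2}\\P(y)^{1/2}&xI\end{smallmatrix}\right)$.
    So $g$ is hyperbolic, and $C(g)$ is given by $x>0$ and $xZ\succ P(y)$.
    Stacking $y_0I_m$ and $S(\zeta)$ gives a linear $2m\times m$ matrix $W(y)$
    with $W^tW=P$. Hence $C(g)$ is defined by the pencil
    $\left(\begin{smallmatrix}Z&W^t\\W&xI\end{smallmatrix}\right)$.

    After the substitution $Z\mapsto Z+P(y)$, the polynomial $g(1,Z,y)$ is the
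    generic symmetric determinant, which is irreducible. Since
    $\det P\not\equiv0$, the variable $x$ does not divide $g$. So $g$ is
    irreducible.
\end{proof}

The next lemma is the well-known uniqueness of representations of the
symmetric determinant. We include a short proof.

\begin{lem}\label{lem:symdet}
    Let $H$ be a pencil on $\Sym\R^m$ with $H(I)=I$ and
    $\det H(Z)=(\det Z)^r$. Then $H$ is unitarily equivalent to
    $Z\mapsto Z\otimes I_r$.
\end{lem}
\begin{proof}
    The matrix $H(Z)$ has the eigenvalues of $Z$, each repeated $r$ times. So
    $H$ preserves semidefiniteness, and the $H(e_ie_i^t)$ are orthogonal
    projections of rank $r$ with sum $I$. We use their ranges to divide
    matrices into blocks.

    Let $i\ne j$ and $H_{ij}=H(e_ie_j^t+e_je_i^t)$. Then
    $H(e_ie_i^t)+\tau H_{ij}+\tau^2H(e_je_j^t)\succeq0$ for all real $\tau$.
    This forces $H_{ij}$ to be supported on the blocks $(i,j)$ and $(j,i)$.
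    Thus $H(Z)=(Z_{ij}U_{ij})_{i,j}$ for constant blocks $U_{ij}$ with
    $U_{ii}=I$. Taking for $Z$ the all-ones matrix, we see that $(U_{ij})$ is
    positive semidefinite of rank $r$. So $U_{ij}=U_i^*U_j$ with unitary
    $r\times r$ matrices $U_i$.
\end{proof}

\begin{thm}\label{thm:many}
    We have $\Exp(g)=\Dim(\cS)$.
\end{thm}
\begin{proof}
    If $A^2=Q\otimes I_r$, then $K(y):=y_0I+iA(\zeta)$ satisfies
    $K^*K=P\otimes I_r$. Hence
    \[
        \det\begin{pmatrix}Z\otimes I_r&K(y)^*\\K(y)&xI\end{pmatrix}
        \ = \ g^r .
    \]

    Conversely, let $g^r=\det L$ with $L(e)=I$. The eigenvalues of $(x,Z,0)$
    are those of $Z$ together with $m$ copies of $x$. So in a suitable
    orthonormal basis, $L(0,I,0)=I_{mr}\oplus0$ and $L(1,0,0)=0\oplus I_{mr}$.
    Moreover, $0\preceq Z\preceq I$ implies $0\preceq L(0,Z,0)\preceq
    L(0,I,0)$, and such $Z$ span $\Sym\R^m$. It follows that
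    \[
        L(x,Z,y) \ = \
        \begin{pmatrix}H(Z)+N(y)&K(y)^*\\K(y)&xI+N'(y)\end{pmatrix}
    \]
    for linear maps $H,N,N',K$ with $H(I)=I$.

    Set $Z=zI$ and compare the coefficients of $z^{mr}$ in $\det L=g^r$. This
    gives $\det(xI+N'(y))=x^{mr}$, so the Hermitian matrix $N'(y)$ is zero.
    Exchanging the roles of $x$ and $z$ gives $N=0$. At $x=1$ we now have
    \[
        \det\bigl(H(Z)-K(y)^*K(y)\bigr) \ = \ \det\bigl(Z-P(y)\bigr)^r .
    \]
    By the case $y=0$ and Lemma~\ref{lem:symdet}, we may assume that
    $H(Z)=Z\otimes I_r$. The case $Z=P(y)+\tau I$ shows that the Hermitian
    matrix $P(y)\otimes I_r-K(y)^*K(y)$ is nilpotent, and hence zero.

    Write $K(y)=y_0K_0+K_1(\zeta)$. The square matrix $K_0$ is unitary, and
    after multiplying $K$ by $K_0^*$ we may assume that $K_0=I$. The terms
    linear in $y_0$ give $K_1+K_1^*=0$. So $K_1=iA$ for a pencil $A$ with
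    $A^2=Q\otimes I_r$, and Proposition~\ref{prop:root} completes the proof.
\end{proof}

\section{Four variables}\label{sec:four}

In this section $g$ is any form of degree $d\ge1$ on $\R^n$, $n\ge3$, that is
hyperbolic with respect to $e$. Extend $e$ to a basis $e,b_2,\dots,b_n$, and
let $p_1=e,p_2,\dots,p_N$ be the points
\[
    e+\nu_2b_2+\dots+\nu_nb_n,\qquad
    \nu\in\mathbb{Z}_{\ge0}^{n-1},\quad \nu_2+\dots+\nu_n\le2d .
\]
We take the $b_i$ so short that all $p_k$ lie in $C(g)$. The number $N\ge6$
depends only on $n$ and $d$. This grid has two properties that we need.

First, a form of degree at most $2d$ that vanishes on the grid is zero. This
is the usual interpolation on a simplicial grid.

Second, let $p_k\mapsto G_k$ be a map to a real vector space such that
$G_j+G_l=2G_k$ whenever $p_j+p_l=2p_k$. Then it extends to a linear map on
$\R^n$. To see this, subtract the linear map that agrees with it for
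$|\nu|\le1$, and use induction on $|\nu|$. If some $\nu_i\ge2$, use the
progression $\nu-2e_i,\ \nu-e_i,\ \nu$. Otherwise $\nu_i=\nu_j=1$ for some
$i\ne j$, and $\nu$ is the midpoint of the points $\nu\pm(e_i-e_j)$, which
belong to the first case.

We write $s=(t,w)\in\R\times\R^3$ and $e'=(1,0)$. Choose rational unit vectors
$q_1,\dots,q_N\in\R^3$, no four in an affine plane, and put
\[
    s_k:=(1,q_k),\qquad x_k(s):=t-\langle q_k,w\rangle .
\]
Any four of the forms $x_k$ are linearly independent. We have $x_k(s_k)=0$ and
$x_l(s_k)>0$ for $l\neq k$. Next, choose nonzero rational linear forms
$m_k(w)$ with $m_k(q_k)=0$, and let $\ell_k:=\{x_k=m_k=0\}\subset\R^4$. We
require that
\begin{enumerate}
\item[(A)] $\ell_k+\ell_l=\R^4$ for $k\ne l$;
\item[(B)] $x_j,x_k,x_l,m_k$ are linearly independent for distinct $j,k,l$.
\end{enumerate}
In $\PP^3$, we are choosing a line $\ell_k$ through $s_k$ in the plane
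$x_k=0$. If the lines are chosen one at a time, each has to miss only finitely
many points of its plane, all different from $s_k$. So such a choice exists.

For a linear map $\beta:\R^3\to\R^n$, define
\begin{equation}\label{eqn:h}
    \varphi(s):=te+\beta(w)-\sum_{k=1}^N\frac{m_k^2}{x_k}\,p_k
    \qquad\text{and}\qquad
    h:=(x_1\cdots x_N)^d\,g(\varphi).
\end{equation}
Then $h$ is a form of degree $d(N+1)$ in four variables with $h(e')=1$. Let
$\varphi_k$ be $\varphi$ with the $k$-th term of the sum omitted. By scaling
down the $m_k$ and taking $\beta$ small, we can also ensure that
\begin{enumerate}
\item[(C)] $\varphi_k(s_k)\in C(g)$ for all $k$.
\end{enumerate}

\begin{lem}\label{lem:easy}
    The form $h$ is hyperbolic with respect to $e'$, and
    $\Exp(g)\subseteq\Exp(h)$. If $C(g)$ is spectrahedral, then so is $C(h)$.
\end{lem}
\begin{proof}
    Let $s$ be real and $\operatorname{Im}\tau>0$. At $s+\tau e'$, no $x_k$
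    vanishes and $\operatorname{Im}\varphi\in C(g)$. By G\r{a}rding's
    theorem~\cite{Garding}, $g$ has no zeros with imaginary part in $C(g)$. So
    $h(s+\tau e')\ne0$, and $h$ is hyperbolic.

    Let $G$ be a pencil with $C(g)=\{G\succ0\}$, and put $Y_k=G(p_k)^{1/2}$
    and $B(s)=G(te+\beta(w))$. Consider the pencil
    \begin{equation}\label{eqn:arrow}
        L(s) \ = \ \begin{pmatrix}
        B(s)&m_1Y_1&\cdots&m_NY_N\\
        m_1Y_1^*&x_1I&&\\
        \vdots&&\ddots&\\
        m_NY_N^*&&&x_NI
        \end{pmatrix}.
    \end{equation}
    Eliminating the blocks $x_kI$ leaves the Schur complement $G(\varphi(s))$.
    So $\det G=g^r$ implies $\det L=h^r$.

    In general, $\{L\succ0\}$ is the set where all $x_k>0$ and
    $\varphi\in C(g)$. It contains $e'$, and $h$ is positive on it. At a
    boundary point, either all $x_k>0$ and $g(\varphi)=0$, or some $x_k=0$. In
    the latter case $L\succeq0$ forces $m_k=0$. Since $h$ vanishes on
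    $\ell_k$, it vanishes on the whole boundary. Hence $\{L\succ0\}$ is the
    component of $\{h\neq0\}$ containing $e'$, which is $C(h)$.
\end{proof}

The point of the construction is that every pencil for a power of $h$ has the
form~\eqref{eqn:arrow}.

\begin{thm}\label{thm:four}
    Under conditions \textup{(A)--(C)}, we have $\Exp(h)=\Exp(g)$.
\end{thm}
\begin{proof}
    Let $h^r=\det L$ with $L(e')=I$. The pencil $L$ has size $dr(N+1)$. Put
    $W_k:=\ker L(s_k)$.

    Near $s_k$ we have
    $h=\prod_{l\ne k}x_l^d\cdot g(x_k\varphi_k-m_k^2p_k)$. By (C), there is a
    constant $c>0$ such that
    \[
        h(s_k+\varepsilon s) \ = \
        c\,\varepsilon^dx_k(s)^d+O(\varepsilon^{d+1})
    \]
    for every $s$. The case $s=e'$ shows that $\dim W_k=dr$. The coefficient
    of $\varepsilon^{dr}$ in $\det L(s_k+\varepsilon s)$ is a nonzero constant
    times the determinant of the compression of $L(s)$ to $W_k$. So this
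    determinant is $x_k(s)^{dr}$. Replacing $s$ by $s+\tau e'$, we see that
    all eigenvalues of the compression equal $x_k(s)$. Being Hermitian, the
    compression is $x_k(s)I$.

    Let $s\in\ell_k$ be close to $s_k$, so that $\varphi_k(s)\in C(g)$ and
    $x_l(s)>0$ for $l\neq k$. For $\tau>0$, the point $\varphi(s+\tau e')$ is
    $\varphi_k(s)$ plus a nonnegative combination of the $p_l$. So it lies in
    $C(g)$, and $h(s+\tau e')>0$. This shows that $L(s)\succeq0$. Hence, for
    any $s\in\ell_k$ and small $\varepsilon$, both matrices
    $L(s_k)\pm\varepsilon L(s)$ are positive semidefinite. We conclude that
    \begin{equation}\label{eqn:kernel}
        L(s)W_k=0\qquad\text{for all } s\in\ell_k .
    \end{equation}

    For $v\in W_k$ and $v'\in W_l$ with $k\ne l$, the linear function
    $s\mapsto v^*L(s)v'$ vanishes on $\ell_k$ and on $\ell_l$. By (A) it is
    zero. In particular, the spaces $W_k$ are mutually orthogonal. Let $W_0$
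    be the orthogonal complement of their sum, which has dimension $dr$. The
    block of $L(s)$ from $W_k$ to $W_0$ vanishes on $\ell_k$
    by~\eqref{eqn:kernel}, and also at $e'$. So it equals $m_k(s)Y_k$ for a
    constant matrix $Y_k$. Thus $L$ has the form~\eqref{eqn:arrow} for some
    pencil $B$. With $G_k:=Y_kY_k^*$, taking the Schur complement gives
    \begin{equation}\label{eqn:schur}
        \det\Bigl(B(s)-\sum_k\frac{m_k^2}{x_k}G_k\Bigr)
        \ = \ g(\varphi(s))^r .
    \end{equation}

    Fix distinct $j,k,l$, and let $s^*\neq0$ be a common zero of
    $x_j,x_k,x_l$. None of the other forms $x_i$ vanishes at $s^*$, and by (B)
    neither do $m_j,m_k,m_l$. Substitute $s^*+\varepsilon s$
    into~\eqref{eqn:schur}, multiply by $\varepsilon^{dr}$, and let
    $\varepsilon\to0$. Since $x_j(s),x_k(s),x_l(s)$ can take any nonzero
    values, we obtain the polynomial identity
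    \begin{equation}\label{eqn:triple}
        \det(a_jG_j+a_kG_k+a_lG_l) \ = \ g(a_jp_j+a_kp_k+a_lp_l)^r .
    \end{equation}
    In particular, $\det G_k=g(p_k)^r>0$, so $G_k\succ0$. As $\det G_1=1$, a
    congruence lets us assume that $G_1=I$.

    If $p_j+p_l=2p_k$, then~\eqref{eqn:triple} gives
    $\det(G_j+G_l-2G_k+\tau G_k)=\tau^{dr}\det G_k$. Since $G_k\succ0$, this
    forces $G_j+G_l=2G_k$. By the second property of the grid, there is a
    pencil $G$ on $\R^n$ with $G(p_k)=G_k$ for all $k$.

    It remains to show that $\det G=g^r$. Let
    $\lambda_1(u),\dots,\lambda_d(u)$ be the eigenvalues of $u$.
    By~\eqref{eqn:triple}, we have $\det(\tau I-G_k)=g(\tau e-p_k)^r$. So
    \begin{equation}\label{eqn:traces}
        \tr G(u)^a \ = \ r\sum_{i=1}^d\lambda_i(u)^a
        \qquad (0\le a\le2d)
    \end{equation}
    holds for $u$ in the grid. Both sides are forms of degree $a$ in $u$,
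    so~\eqref{eqn:traces} holds everywhere. For $\chi(\tau)=g(\tau e-u)$, it
    gives $\tr\chi(G(u))^2=0$. Hence every eigenvalue of $G(u)$ is one of the
    $\lambda_i(u)$. Applying~\eqref{eqn:traces} to Lagrange interpolation
    polynomials shows that its multiplicity in $G(u)$ is $r$ times its
    multiplicity as an eigenvalue of $u$.
\end{proof}

So far $\beta$ has played no role. We use it to preserve irreducibility.

\begin{prop}\label{prop:irred}
    If $g$ is irreducible over $\C$, then there are arbitrarily small rational
    $\beta$ for which $h$ is irreducible over $\C$.
\end{prop}
\begin{proof}
    We use Bertini's theorem in the following form~\cite[\S6]{Jouanolou}. If a
    morphism from an integral complex variety to a projective space has image
    of dimension at least two, then the preimage of a general hyperplane is
    integral.

    For every $\beta$, the form $h$ is monic in $t$. Its restriction to
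    $x_k=0$ is $(-m_k^2)^dg(p_k)\prod_{l\ne k}x_l^d\neq0$. So every component
    of $\{h=0\}$ meets
    $\Omega:=\{s\in\C^4:x_1\cdots x_N\ne0,\ w\ne0\}$, and it is enough to make
    the scheme $\{h=0\}\cap\Omega$ integral.

    Write $\varphi=\psi+\beta$, and denote coordinates in $\C^n$ by
    superscripts. Let $\mathcal X_0=\Omega\times\{g=0\}$, with points $(s,u)$.
    For $1\le i\le n$, let $\mathcal X_i\subset\mathcal X_{i-1}$ be defined by
    $u^i-\psi^i(s)=\beta^i(w)$. Then $\mathcal X_0$ is integral and
    $\mathcal X_n\cong\{h=0\}\cap\Omega$. For every $\beta$, the map
    $(w_1:w_2:w_3)$ from $\mathcal X_n$ to $\PP^2$ is dominant. Hence the
    morphism
    \[
        \bigl(u^i-\psi^i(s):w_1:w_2:w_3\bigr):\ \mathcal X_{i-1}\to\PP^3
    \]
    has image of dimension at least two. For general $\beta^i$, the scheme
    $\mathcal X_i$ is the preimage of a general hyperplane. We can therefore
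    choose $\beta^1,\dots,\beta^n$ in turn, small and rational, so that each
    $\mathcal X_i$ is integral.
\end{proof}

\section{Undecidability}\label{sec:undecidable}

Combining the previous sections gives a universality theorem.

\begin{thm}\label{thm:universal}
    For every unitary system $\cS$ there is a form $h$ in four variables,
    hyperbolic with respect to $(1,0,0,0)$ and irreducible over $\C$, such
    that $C(h)$ is spectrahedral and
    \[
        \Exp(h) \ = \ \Dim(\cS).
    \]
    The degree of $h$ depends only on the shape of $\cS$. If $\cS$ is
    rational, then $h$ has rational coefficients and can be computed from
    $\cS$.
\end{thm}
\begin{proof}
    Apply the construction~\eqref{eqn:h} to the form~\eqref{eqn:g}, with
    $\beta$ as in Proposition~\ref{prop:irred}. The properties of $h$ follow
    from Lemmas~\ref{lem:g} and~\ref{lem:easy} and Theorems~\ref{thm:many}
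    and~\ref{thm:four}. Its degree depends only on $m$, and hence only on the
    shape of $\cS$.

    All choices in Section~\ref{sec:four} can be made rational. For rational
    $g$, the conditions on these choices, including the irreducibility of $h$,
    are decidable by Tarski's algorithm for the real field. So a valid choice
    is found by enumeration.
\end{proof}

To keep the degree fixed, we encode Diophantine equations in unitary systems
of a fixed shape. Both ingredients are classical. The Casimir operator of
$\mathfrak{su}(2)$ produces integers, and the relation $UV=\omega VU$ has a
finite-dimensional unitary solution only when $\omega$ is a root of unity.

\begin{lem}\label{lem:dioph}
    From $f\in\mathbb Z[n_1,\dots,n_k]$ of degree at most $\delta$, one can
    compute a rational unitary system $\cS_f$, whose shape depends only on $k$
    and $\delta$, such that $\Dim(\cS_f)\ne\varnothing$ if and only if $f$ has
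    a zero in nonzero integers.
\end{lem}
\begin{proof}
    By the singular value decomposition, the square matrices of norm at most
    one are exactly the averages of two unitaries. So we may use such
    contractions as unknowns. Let $\omega=(3+4i)/5$. It is not an algebraic
    integer, and hence not a root of unity.

    For $1\le j\le k$, take Hermitian contractions $T_j,X_j,Y_j,Z_j$, a
    contraction $K_j$, and unitaries $U_j,V_j$. We require that each $T_j$
    commute with all of these matrices, for all indices, and that
    \begin{gather*}
        [X_j,Y_j]=2iT_jZ_j,\qquad [Y_j,Z_j]=2iT_jX_j,\qquad
        [Z_j,X_j]=2iT_jY_j,\\
        X_j^2+Y_j^2+Z_j^2+T_j^2=I,\qquad U_jV_j-\omega V_jU_j=T_jK_j .
    \end{gather*}
    Finally, we require that $\tilde f(T_1,\dots,T_k)=0$, where
    \[
        \tilde f(\tau):=(\tau_1\cdots\tau_k)^\delta
        f(1/\tau_1,\dots,1/\tau_k).
    \]

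    Given a solution, restrict it to a joint eigenspace of the $T_j$, with
    eigenvalues $\tau_j$. If $\tau_j=0$, then taking determinants in
    $U_jV_j=\omega V_jU_j$ shows that $\omega$ is a root of unity. So
    $\tau_j\ne0$. The matrices $(J_1,J_2,J_3)=(X_j,Y_j,Z_j)/2\tau_j$ satisfy
    $[J_1,J_2]=iJ_3$ and its cyclic shifts. On an irreducible summand of
    dimension $n$, we have $J_1^2+J_2^2+J_3^2=(n^2-1)/4$. Comparing with the
    quadratic relation gives $\tau_j=\pm1/n$. So $(1/\tau_1,\dots,1/\tau_k)$
    is a zero of $f$ in nonzero integers.

    Conversely, let $(n_1,\dots,n_k)$ be such a zero, and put $T_j=I/n_j$.
    Take $X_j,Y_j,Z_j$ from the irreducible representation of dimension
    $|n_j|$. They are contractions by the quadratic relation. Choose a root of
    unity $\omega_j$ with $|\omega_j-\omega|\le1/|n_j|$. Let $U_j,V_j$ be
    clock and shift matrices with $U_jV_j=\omega_jV_jU_j$, and put
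    $K_j=n_j(\omega_j-\omega)V_jU_j$. Letting these $2k$ families act on
    separate tensor factors gives a solution.
\end{proof}

\begin{thm}\label{thm:undecidable}
    There is a degree $d_0$ for which no algorithm solves the following
    problem: given a rational form $h$ of degree $d_0$ in four variables,
    hyperbolic with respect to $(1,0,0,0)$, decide whether some power of $h$
    has a definite determinantal representation. This remains so if $h$ is
    promised to be irreducible over $\C$ and to have a spectrahedral cone.
\end{thm}
\begin{proof}
    By the theorem of Davis, Putnam, Robinson, and
    Matiyasevich~\cite{Matiyasevich}, there is an integer polynomial
    $f(a,n_1,\dots,n_k)$ for which it is undecidable, given $a\in\mathbb N$,
    whether $f(a,\cdot)$ has an integer zero. Writing each variable as a
    difference of two, we may ask for a zero in nonzero integers. The systems
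    $\cS_{f(a,\cdot)}$ all have the same shape. Theorem~\ref{thm:universal}
    turns them into forms $h_a$ of one degree, and $h_a$ has an exponent
    exactly when $f(a,\cdot)$ has such a zero.
\end{proof}

By the Helton--Vinnikov theorem, the number of variables cannot be lowered.

\begin{cor}
    No computable function of $h$ bounds the least exponent of those rational
    hyperbolic forms of degree $d_0$ in four variables that have one.
\end{cor}
\begin{proof}
    For fixed $r$, the statement $r\in\Exp(h)$ is decidable by Tarski's
    algorithm. A computable bound would contradict
    Theorem~\ref{thm:undecidable}.
\end{proof}

\section{Spectral polyhedra}\label{sec:spectral}

Write $\lambda(A)$ for the vector of eigenvalues of $A\in\Sym\R^d$, and fix
$a\in\R^d$. The basic spectral polyhedra in~\cite{SS} are defined by the
inequalities $\langle\sigma a,\lambda(A)\rangle\le b$, where $\sigma$ runs
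through the symmetric group $\mathfrak S_d$. Question~1 of that paper asks,
for general $a$ and $d\ge3$, whether these $d!$ numbers are the eigenvalues of
a real symmetric pencil of size $d!$. The obstruction is topological.

\begin{thm}\label{thm:question}
    Let $d\ge3$, and let $a\in\R^d$ have distinct entries. There is no linear
    map $L:\Sym\R^d\to\Sym\R^{d!}$ such that, for every $A$, the eigenvalues
    of $L(A)$ are the numbers $\langle\sigma a,\lambda(A)\rangle$ with
    $\sigma\in\mathfrak S_d$.
\end{thm}
\begin{proof}
    Suppose that $L$ exists. For an orthogonal matrix $\rho$, the eigenvalues
    of the pencil $L_\rho(\mu):=L(\rho\diag(\mu)\rho^t)$ are the distinct
    linear forms $\langle\sigma a,\mu\rangle$. By a theorem of Motzkin and
    Taussky~\cite{MT}, the matrices in a symmetric pencil with linear
    eigenvalues commute. So there are mutually orthogonal common eigenlines
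    $E_\sigma(\rho)$. They depend continuously on $\rho$, as one sees by
    fixing a generic $\mu$.

    Let $SO(3)$ and $\mathfrak S_3$ act on the first three coordinates. For
    $\rho\in SO(3)$, the sum of the six lines $E_\sigma(\rho)$ with
    $\sigma\in\mathfrak S_3$ is an eigenspace of
    $L_\rho(0,0,0,\mu_4,\dots,\mu_d)$ for generic $\mu_j$. It is therefore
    independent of $\rho$. The group $S^3$ of unit quaternions covers $SO(3)$
    and is simply connected. Choosing unit vectors on the six lines thus gives
    a continuous map $\Theta:S^3\to SO(6)$.

    Let $\rho_\theta$ be $\rho$ multiplied on the right by the rotation
    through $\theta$ in the first two coordinates. The plane
    $E_\sigma(\rho_\theta)\oplus E_{(12)\sigma}(\rho_\theta)$ is an eigenspace
    of $L_\rho(0,0,\mu_3,\dots,\mu_d)$ for generic $\mu_j$, so it does not
    depend on $\theta$. On this plane,
    \[
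        L_{\rho_\theta}(1,-1,0,\dots,0) \ = \
        \cos(2\theta)\,L_1+\sin(2\theta)\,L_2
    \]
    with constant symmetric $L_1,L_2$, and the eigenvalues are $\pm c$ for a
    constant $c\ne0$. So $L_1$ and $L_2$ are traceless, orthogonal, and of
    equal norm, and the eigenlines rotate through $\pm\theta$. At
    $\theta=\pi$, all six unit vectors have changed sign. The same holds for
    rotations in the second and third coordinates. These two half-turns lift
    to anticommuting quaternions $\mathbf i,\mathbf j$ of square $-1$, and we
    have
    \[
        \Theta(q\mathbf i) \ = \ \Theta(q\mathbf j) \ = \ -\Theta(q)
        \qquad\text{for all } q\in S^3 .
    \]

    Lift $\Theta$ to $\widetilde\Theta:S^3\to\mathrm{Spin}(6)$. The two
    preimages $\pm e_1\cdots e_6$ of $-I$ are central and have square $-1$. By
    connectedness, multiplying $q$ on the right by $\mathbf i$ multiplies
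    $\widetilde\Theta(q)$ by a fixed one of them, and likewise for
    $\mathbf j$. Now $\mathbf i^2=-1$ gives
    $\widetilde\Theta(-q)=-\widetilde\Theta(q)$, whereas
    $\mathbf{ij}=-\mathbf{ji}$ gives
    $\widetilde\Theta(-q)=\widetilde\Theta(q)$. This is a contradiction.
\end{proof}

\section{Remarks and open questions}\label{sec:misc}

\subsection*{Sets of exponents}
Consider the system in which $W$ commutes with $U$ and $V$, the relation
$UV=WVU$ holds, and $W$ is annihilated by the $q$-th cyclotomic polynomial.
Taking determinants on the eigenspaces of $W$ shows that the size of any
solution is divisible by $q$, and clock and shift matrices give all such
sizes. So for every $q$, some irreducible hyperbolic form in four variables
has exactly the multiples of $q$ as its exponents.

Now consider the single equation $UV=\omega VU$ with $|\omega|=1$. The
form~\eqref{eqn:g} depends continuously and semialgebraically on $\omega$. The
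conditions $p_k\in C(g)$ and (C) are open, so one choice of the data in
Section~\ref{sec:four} works along a small arc. This gives a continuous
semialgebraic family $h_\omega$ that has an exponent exactly when $\omega$ is
a root of unity. In a suitable degree, the quaternary forms with an exponent
therefore make up a set that is neither closed nor semialgebraic.

\subsection*{Generalized Clifford algebras}
Netzer and Thom~\cite{NT12,NT14} attach to a hyperbolic form a finitely
presented $*$-algebra. For an irreducible form, this algebra has a
finite-dimensional representation exactly when the form has an exponent.
Theorem~\ref{thm:undecidable} shows that this condition cannot be tested
algorithmically. Our surfaces are singular along the lines $\ell_k$, and we
have made no attempt to keep their degree small.

\begin{quest}
    Is the existence of an exponent decidable for smooth hyperbolic surfaces?
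    What is the least degree in which it is undecidable, in any number of
    variables?
\end{quest}

\subsection*{Extra factors}
For irreducible $h$, a pencil for a power of $h$ is a spectrahedral
representation of $C(h)$ whose determinant has no other factor. Our cones are
all spectrahedral once further factors are allowed. With the generalized Lax
conjecture refuted, the natural remaining problem is the following.

\begin{quest}
    Is it decidable whether a hyperbolicity cone is spectrahedral?
\end{quest}

The proof of Theorem~\ref{thm:question} uses that the matrices are real and
that each eigenvalue occurs once. We do not know whether the forms
$\prod_\sigma(t-\langle\sigma a,\lambda(A)\rangle)$ have an exponent for
$d\ge3$.

\begin{thebibliography}{99}

\bibitem{Branden}
{\sc P.~Br\"and\'en}, {\em Obstructions to determinantal representability},
Adv. Math., 226 (2011), pp.~1202--1212.

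\bibitem{Garding}
{\sc L.~G\r{a}rding}, {\em An inequality for hyperbolic polynomials}, J. Math.
Mech., 8 (1959), pp.~957--965.

\bibitem{HV}
{\sc J.~W. Helton and V.~Vinnikov}, {\em Linear matrix inequality
representation of sets}, Comm. Pure Appl. Math., 60 (2007), pp.~654--674.

\bibitem{Jouanolou}
{\sc J.-P. Jouanolou}, {\em Th\'eor\`emes de Bertini et applications}, vol.~42
of Progress in Mathematics, Birkh\"auser, Boston, 1983.

\bibitem{KY}
{\sc L.~K\"uhne and G.~Yashfe}, {\em Representability of matroids by
$c$-arrangements is undecidable}, Israel J. Math., 252 (2022), pp.~95--147.

\bibitem{Kummer}
{\sc M.~Kummer}, {\em A note on the hyperbolicity cone of the specialized
V\'amos polynomial}, Acta Appl. Math., 144 (2016), pp.~11--15.

\bibitem{KN}
{\sc M.~Kummer and T.~Netzer}, {\em The generalized Lax conjecture for
strictly hyperbolic polynomials}, arXiv:2609.24542, 2026.

\bibitem{Lax}
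{\sc P.~D. Lax}, {\em Differential equations, difference equations and matrix
theory}, Comm. Pure Appl. Math., 11 (1958), pp.~175--194.

\bibitem{LPR}
{\sc A.~S. Lewis, P.~A. Parrilo, and M.~V. Ramana}, {\em The Lax conjecture is
true}, Proc. Amer. Math. Soc., 133 (2005), pp.~2495--2499.

\bibitem{Matiyasevich}
{\sc Yu.~V. Matiyasevich}, {\em Hilbert's tenth problem}, MIT Press,
Cambridge, MA, 1993.

\bibitem{MT}
{\sc T.~S. Motzkin and O.~Taussky}, {\em Pairs of matrices with property L},
Trans. Amer. Math. Soc., 73 (1952), pp.~108--114.

\bibitem{NPT}
{\sc T.~Netzer, D.~Plaumann, and A.~Thom}, {\em Determinantal representations
and the Hermite matrix}, Michigan Math. J., 62 (2013), pp.~407--420.

\bibitem{NT12}
{\sc T.~Netzer and A.~Thom}, {\em Polynomials with and without determinantal
representations}, Linear Algebra Appl., 437 (2012), pp.~1579--1595.

\bibitem{NT14}
{\sc T.~Netzer and A.~Thom}, {\em Hyperbolic polynomials and generalized
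Clifford algebras}, Discrete Comput. Geom., 51 (2014), pp.~802--814.

\bibitem{OAI1}
{\sc OpenAI}, {\em A nonspectrahedral hyperbolicity cone}, preprint,
\url{https://github.com/openai/math}, September 2026.

\bibitem{OAI2}
{\sc OpenAI}, {\em Hyperbolicity cones without semidefinite lifts}, preprint,
\url{https://github.com/openai/math}, October 2026.

\bibitem{SS}
{\sc R.~Sanyal and J.~Saunderson}, {\em Spectral polyhedra}, arXiv:2001.04361,
2020.

\bibitem{Slofstra}
{\sc W.~Slofstra}, {\em The set of quantum correlations is not closed}, Forum
Math. Pi, 7 (2019), e1.

\end{thebibliography}

\end{document}
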